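\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,urlcolor=blue,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\newcommand{\Real}{\mathbb R}
\newcommand{\Circle}{\mathbb{S}^{1}}
\newcommand{\DiffS}{\mathrm{Diff}(\mathbb{S}^{1})}
\newcommand{\VectS}{\mathrm{Vect}(\mathbb{S}^{1})}
\newcommand{\CS}{\mathrm{C}^{\infty}(\mathbb{S}^{1})}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\Seq}{\{0,1\}^{\mathbb N}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

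\begin{document}

\title[Chaotic geodesics of invariant metrics]{Chaotic geodesics of invariant metrics on the diffeomorphism group of the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The right-invariant $L^2$ and $H^1$ metrics on the diffeomorphism group of the circle lead to integrable equations. We prove that the geodesic flow of the $H^k$ metric is chaotic for every $k\ge2$: the geodesics issued from a single arc of smooth initial velocities realize all infinite sequences of two symbols, and the topological entropy is positive. The same is true for every positive differential inertia operator with constant coefficients and of order at least four.
\end{abstract}

\maketitle


\section{Introduction}

A continuous medium that moves by inertia alone follows a geodesic on a group of diffeomorphisms \cite{Arn66}. For a periodic one-dimensional medium this group is $\DiffS$, where $\Circle=\Real/2\pi\mathbb Z$. The kinetic energy $\frac12\int u\,Au\,dx$ of a velocity field $u\in\VectS$ is specified by an \emph{inertia operator} $A$, and it determines a right-invariant metric. A path $\varphi(t)$ is a geodesic precisely when $u=\varphi_t\circ\varphi^{-1}$ solves the \emph{Euler equation}
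\begin{equation}\label{equ:Euler}
    m_t+um_x+2u_xm=0,\qquad m=Au .
\end{equation}
The $H^k$ metric corresponds to $A=1-D^2+\dots+(-1)^kD^{2k}$, with $D=\partial_x$. For $k=0$ one obtains the inviscid Burgers equation, and for $k=1$ the Camassa-Holm equation \cite{CH93}, which is completely integrable \cite{CM99}. It is natural to ask whether the higher metrics share this regular behaviour.

Constantin and Kolev \cite{CK06} proved that for $k\ge2$ no modified Lie-Poisson structure makes \eqref{equ:Euler} bi-Hamiltonian (see \cite{CKL06,KM03} for the Virasoro group). Holm and Hone \cite{HH03} found that the Painlev\'e and prolongation tests fail for $A=(1-D^2)(4-D^2)$. Such results exclude particular mechanisms of integrability, but they do not tell how geodesics behave. Equation \eqref{equ:Euler} has particle-like solutions, called \emph{pulsons}, whose two-body problem is integrable, and in the simulations of Fringer and Holm \cite{FH01} they collide much like solitons. The expectation expressed in \cite{HH03} is that the many-body problem is nevertheless not integrable. Chaotic motions have been constructed for long finite times in several Hamiltonian wave equations \cite{BGGH23,GGMP21}, and for all time in ideal fluids on specially designed manifolds of high dimension \cite{Tor22}. We know of no such result for an invariant metric on $\DiffS$.

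Our main result, Theorem~\ref{thm:main}, is that \eqref{equ:Euler} is chaotic for every $H^k$ metric with $k\ge2$, and more generally for every constant coefficient differential operator $A$ of order $2k\ge4$ with positive symbol. There is an arc in $\CS$ whose points give rise to smooth solutions following, for all positive times, any prescribed sequence of two symbols. These solutions stay in a compact subset of $H^k$, on which the flow has positive topological entropy. The arc can be taken as close to a rigid rotation as we wish in the energy norm. Along the way we prove that three pulsons on a short circle already move chaotically (Theorem~\ref{thm:pulsons}).

The motions are easy to describe. Two heavy pulsons oscillate about antipodal positions, and a light one drifts between them. When it reaches a heavy pulson it slowly takes over its momentum, and the former heavy pulson drifts on. The duration of the exchange is very sensitive to the light momentum, which in turn depends on the phase of the oscillation during the drift. This mechanism is modelled on the near-parabolic motions of the Sitnikov problem \cite{Mos73}. The dependence on the phase is the Mather invariant of an interval diffeomorphism, cf.\ \cite{Yoc95}. We compute it to first order by Melnikov's method \cite{Mel63}, and show that it is nontrivial by analytic continuation in the length of the circle. Finally, we replace each pulson by a smooth bump with a small dipole moment, a device suggested by the merging of particles into jets observed in \cite{CHJM14,MM13}. The dipole makes the bump contract, so that the smooth solution obeys the pulson equations, up to a small error, forever.


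\section{Preliminaries}

Throughout the paper $A=a(-iD)$, where $a$ is an even real polynomial of degree $2k\ge4$ which is positive on $\Real$. The metric is then a smooth strong Riemannian metric on the group of diffeomorphisms of class $H^k$, and it is geodesically complete \cite{BV17}. Geodesics with smooth initial velocity remain smooth (see also \cite{EK14}). Thus \eqref{equ:Euler} defines a continuous flow on $H^k(\Circle)$ which preserves $\CS$. The energy $\frac12\int mu\,dx$ and the momentum $\int m\,dx$ are conserved, and along a smooth geodesic starting at the identity we have
\begin{equation}\label{equ:transport}
    m(t,\varphi(t,x))\,\varphi_x(t,x)^2=m(0,x).
\end{equation}
If $u(t,x)$ is a solution, so is $cu(ct,x)$ for $c>0$. We compare velocity fields modulo rotations, by means of
\begin{equation*}
    \dist(u,v)=\min_{c\in\Real}\|u(\cdot+c)-v\|_{L^2}.
\end{equation*}

\begin{definition}\label{def:chaos}
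A family of solutions $u^\sigma$, indexed by the sequences $\sigma=(\sigma_1,\sigma_2,\dots)\in\Seq$, is \emph{chaotic} if
\begin{enumerate}
\item the set $\{u^\sigma(t):\ \sigma\in\Seq,\ t\ge0\}$ is relatively compact in $H^k$;
\item there are $T_*,\varepsilon_0>0$ such that, whenever $\sigma_j\ne\sigma_j'$,
\begin{equation*}
    \max_{0\le t\le jT_*}\dist\big(u^\sigma(t),u^{\sigma'}(t)\big)\ge\varepsilon_0 .
\end{equation*}
\end{enumerate}
\end{definition}

\begin{remark}\label{rem:entropy}
The closure of the set in (1) is compact and forward invariant. It contains $2^j$ orbits which are pairwise $\varepsilon_0$-separated by the time $jT_*$. Hence the topological entropy of the flow on it is at least $(\log2)/T_*$.
\end{remark}

We will work with functions of period $2L$. For $L=\pi/n$ these are the functions on $\Circle$ with $n$-fold symmetry. The inverse of $A$ is the convolution with the \emph{Green function}
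\begin{equation*}
    G(x)=\frac1{2L}\sum_{j\in\mathbb Z}\frac{e^{i\pi jx/L}}{a(\pi j/L)} .
\end{equation*}
It is even about $0$ and about $L$, and $G''$ is Lipschitz since $k\ge2$. On $[0,2L]$ it coincides with an entire solution of $AG=0$. Complex values of the variable always refer to this entire function.

To describe the dependence on $L$, notice that $a_L(z)=L^{2k}a(z/L)$ is a polynomial in $(L,z)$, and that
\begin{equation}\label{equ:rescale}
    G(Ly)=\frac1{2La(0)}+\frac{L^{2k-1}}2\,\widetilde G_L(y),\qquad
    \widetilde G_L(y)=\sum_{j\ne0}\frac{e^{i\pi jy}}{a_L(\pi j)} .
\end{equation}

\begin{lemma}\label{lem:Green}
The function $\widetilde G_L(y)$, $0\le y\le2$, extends holomorphically to all $y\in\mathbb C$ and all $L$ in a complex neighbourhood of $[0,\infty)$. Moreover $\widetilde G_0''(1)>0$, so that $G''(L)>0$ for small $L>0$.
\end{lemma}

\begin{proof}
For $0\le y\le2$ the function $e^{iz(y-1)}/\sin z$ is uniformly bounded on the circles $|z|=(j+\frac12)\pi$. The residue theorem gives
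\begin{equation*}
    \widetilde G_L(y)=-\frac1{2\pi i}\oint\frac{e^{iz(y-1)}}{a_L(z)\sin z}\,dz ,
\end{equation*}
where the contour surrounds $0$ and the zeros of $a_L$, but no other zero of $\sin z$. Near any $L\ge0$ the contour can be kept fixed, which proves the first assertion. Since $a_0(z)$ is a positive multiple of $z^{2k}$, the number $\widetilde G_0''(1)$ is a positive multiple of $\sum_{j\ge1}(-1)^{j-1}j^{2-2k}>0$.
\end{proof}

\begin{definition}
A system of \emph{pulsons} \cite{FH01} is a solution of the form $u=\sum_ip_i(t)\,G(x-x_i(t))$, where
\begin{equation}\label{equ:pulsons}
    \dot x_i=u(x_i),\qquad \dot p_i=-p_i\,u_x(x_i).
\end{equation}
\end{definition}

These are Hamilton's equations for the energy $H=\frac12\sum_{i,j}p_ip_jG(x_i-x_j)$. They preserve the order of the positions $x_i$, the signs of the momenta $p_i$, and the sum $\sum p_i$, which we normalize to be $2$. Solutions with positive momenta exist for all time.

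\begin{example}\label{exa:two}
Consider two pulsons with momenta $1+\eta$ and $1-\eta$. In a frame moving with their midpoint, their positions are $\xi$ and $L-\xi$, and \eqref{equ:pulsons} becomes
\begin{equation}\label{equ:two}
    \dot\xi=\eta\big(G(0)-G(L-2\xi)\big),\qquad \dot\eta=(1-\eta^2)\,G'(L-2\xi),
\end{equation}
with $H=2G(0)-(1-\eta^2)(G(0)-G(L-2\xi))$. Assume that $G''(L)>0$. Then the origin is a nondegenerate minimum of $H$, and its frequency $\Omega>0$ is given by
\begin{equation}\label{equ:Omega}
    \Omega^2=2\big(G(0)-G(L)\big)\,G''(L).
\end{equation}
For small $\rho$ let $\gamma$ be the closed orbit through $(\rho,0)$, and let $2\pi/\nu$ be its period. We parametrize it by the \emph{phase} $\theta\in\Real/2\pi\mathbb Z$, with $\dot\theta=\nu$ and $\theta=0$ at $(\rho,0)$. These objects are analytic in $\rho$. Exchanging the two pulsons replaces $(\xi,\eta)$ by $(-\xi,-\eta)$. This is a symmetry of \eqref{equ:two} which preserves $\gamma$, so it acts by $\theta\mapsto\theta+\pi$. In particular $\nu$ is even in $\rho$, and
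\begin{equation*}
    \nu=\Omega+O(\rho^2),\quad \xi=\rho\cos\theta+O(\rho^2),\quad
    \eta=-\frac{\rho\,\Omega\sin\theta}{G(0)-G(L)}+O(\rho^2).
\end{equation*}
\end{example}


\section{Test particles between two pulsons}

We keep the notation of Example~\ref{exa:two}. In the \emph{gap} $\xi<x<L-\xi$, the velocity field seen from the moving frame is
\begin{equation*}
    V(\theta,x)=(1+\eta)G(x-\xi)+(1-\eta)G(L-\xi-x)-G(0)-G(L-2\xi).
\end{equation*}
A third pulson of infinitesimal momentum $q$, which we call a \emph{test particle}, moves according to
\begin{equation*}
    \dot x=V,\qquad \dot q=-qV_x .
\end{equation*}
For $0\le x\le L$ set
\begin{equation*}
    g(x)=G(x)-G(L),\quad b(x)=g(L-x),\quad U=g+b-g(0),\quad Z=\frac{g-b}{g(0)} .
\end{equation*}
Then $V=U+\rho V_1+O(\rho^2)$, where
\begin{equation}\label{equ:V1}
    V_1=-\Omega Z\sin\theta-(g'-b')\cos\theta .
\end{equation}
The Fourier series
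\begin{equation*}
    U(x)=\frac1L\sum_{j\in\mathbb Z}\frac{\cos(2\pi jx/L)-1}{a(2\pi j/L)}
\end{equation*}
shows that $U<0$ on $(0,L)$ and that $U$ has zeros of order exactly two at $0$ and $L$. Hence the travel time
\begin{equation*}
    \tau(x)=\int_{L/2}^x\frac{dy}{U(y)}
\end{equation*}
equals $\alpha/x+O(|\log x|)$ near $0$, with $\alpha=-2/U''(0)>0$. We take $\rho$ so small that $V(\theta,L/2)<0$ and
\begin{equation*}
    \beta(\theta)=-\frac{V_{xx}(\theta,\xi)}{2(1+\eta)}>0
\end{equation*}
for all $\theta$, and we denote by $\bar\beta$ the mean value of $\beta$. In the next lemma $y$ stands for $x-\xi$ in the case of the sign $+$, and for $L-\xi-x$ in the case of the sign $-$.

\begin{lemma}\label{lem:Fatou}
For small $\rho$, every test particle tends to the left end of the gap as $t\to+\infty$ and to the right end as $t\to-\infty$. There are functions $\Psi_\pm(\theta,x)$ on the gap, $2\pi$-periodic in $\theta$ and analytic in $(\theta,x,\rho)$, with the following properties.
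\begin{enumerate}
\item $\nu\,\partial_\theta\Psi_\pm+V\partial_x\Psi_\pm=\nu$, and $\Psi_\pm=\Omega\tau$ for $\rho=0$.
\item The functions $Y_\pm=-\nu/(\bar\beta\,\partial_x\Psi_\pm)$ are positive, and as $y\to0$
\begin{equation*}
    Y_\pm=(1\pm\eta)\,y^2\,(1+O(y)),\qquad \partial_xY_\pm=O(y).
\end{equation*}
\item As a function of $(y,\rho)$, each $\Psi_\pm$ is holomorphic and $O(1/|y|)$ for small complex $y,\rho$ with $|\arg y|<\pi/4$, uniformly in $\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\phi_\theta$ be the flow of $V$ from phase $0$ to phase $\theta$, and let $\Pi=\phi_{2\pi}$. For $0\le\theta\le2\pi$ these maps are holomorphic near the closed gap and in $\rho$. At the left end $\phi_\theta'=1/(1+\eta)$, by \eqref{equ:pulsons}. Since $\frac d{dt}(\phi''/\phi')=V_{xx}\phi'$, the map $\Pi$ has there the form
\begin{equation}\label{equ:germ}
    y\mapsto y-cy^2+O(y^3),\qquad c=2\pi\bar\beta/\nu .
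\end{equation}
At the right end $\beta(\theta)$ is replaced by $\beta(\theta+\pi)$, so $\Pi^{-1}$ has the form \eqref{equ:germ} with the same $c$. For $\rho=0$ we have $\Pi(x)<x$ in the whole gap. By \eqref{equ:germ} this persists for small $\rho$, which proves the first assertion.

We now use the classical construction of Fatou coordinates, cf.\ \cite[\S10]{Mil06}. In the variable $z=1/(cy)$ at the left end, $\Pi(z)=z+1+c_1/z+O(z^{-2})$. If $\Phi_0(z)=z-c_1\log z$, then $e=\Phi_0\circ\Pi-\Phi_0-1$ is $O(z^{-2})$. Therefore the series in
\begin{equation*}
    \Phi=\Phi_0+\sum_{j\ge0}e\circ\Pi^j
\end{equation*}
converges uniformly, and is bounded, for $\re z$ large and $\rho$ small and complex. We have $\Phi\circ\Pi=\Phi+1$, and Cauchy's estimates give $\Phi'=1+O(1/z)$ and $\Phi''=O(1/z^2)$ for real $z$. The functional equation extends $\Phi$ to the whole gap. Put
\begin{equation*}
    \Psi_+(\theta,\cdot)=\theta+2\pi\,\Phi\circ\phi_\theta^{-1}+\text{const},\qquad \Psi_+(0,L/2)=0 .
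\end{equation*}
This function is periodic in $\theta$ and satisfies (3) and the equation in (1). Moreover $Y_+=y^2/\Phi'(z)$ for $\theta=0$, and $Y_+(\theta,\phi_\theta)=\phi_\theta'\,Y_+(0,\cdot)$, which gives (2). For $\rho=0$, the difference $\Psi_+(0,\cdot)-\Omega\tau$ is a periodic function of $\tau$ whose derivative tends to $0$ as $\tau\to+\infty$, so it vanishes. The function $\Psi_-$ is obtained in the same way from $\Pi^{-1}$ at the right end, with $-\Phi$ in place of $\Phi$.
\end{proof}

Differentiating (1) we get $\nu\,\partial_\theta Y_\pm+V\partial_xY_\pm=V_xY_\pm$. Hence, along a test particle,
\begin{equation}\label{equ:invariants}
    \frac d{dt}\,(qY_\pm)=0,\qquad \frac d{dt}\,\partial_xY_\pm=qY_\pm\cdot\frac{V_{xx}}q .
\end{equation}
The passage through the gap is described by the functions
\begin{equation*}
    F(\theta)=\log\frac{Y_+(\theta,L/2)}{Y_-(\theta,L/2)},\qquad d_\pm(\theta)=\partial_xY_\pm(\theta,L/2).
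\end{equation*}

To compute $F$, let $f=2(gb'-g'b)/U$. For $\ell\in\mathbb C$ and $\omega=e^\ell$ define
\begin{equation}\label{equ:Lambda}
    \Lambda(\ell)=\int_{L/2}^0f(x)\,e^{-\omega\tau(x)}\,\frac{dx}{U(x)} .
\end{equation}
The path follows the real axis down to a small $r_0>0$, turns through the angle $\im\ell$ on the circle $|x|=r_0$, and then goes radially to $0$. The function $\tau$ is continued along it. On the last piece $\omega\tau\sim\alpha|\omega|/|x|$, so the integral converges. By Cauchy's theorem it does not depend on $r_0$, and the last piece may be turned by any angle smaller than $\pi/2$. In particular $\Lambda$ is entire. The \emph{Melnikov coefficient} is the real number
\begin{equation}\label{equ:Melnikov}
    \MM(L)=\Lambda\Big(\log\Omega+\frac{i\pi}2\Big)+\Lambda\Big(\log\Omega-\frac{i\pi}2\Big).
\end{equation}

\begin{lemma}\label{lem:expansion}
In the $C^1$ norm,
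\begin{equation*}
    F(\theta)=-\rho\,\frac{\Omega\,\MM(L)}{g(0)}\,\sin\theta+O(\rho^2).
\end{equation*}
\end{lemma}

\begin{proof}
Write $\Psi_\pm=\Omega\tau+\rho\Psi^1_\pm+O(\rho^2)$ and $\mathcal D=\Omega\partial_\theta+U\partial_x$. Then $\mathcal D\Psi_\pm^1=-\Omega V_1/U$. From \eqref{equ:V1} and $U+g(0)=g+b$ we get
\begin{equation*}
    \frac{V_1}U=\mathcal D\Big(\frac{Z\cos\theta}U\Big)+\frac{f\cos\theta}{g(0)} .
\end{equation*}
Therefore the Fourier coefficients $\chi_j^\pm(x)$ of $\Psi_\pm^1+\Omega Z\cos\theta/U$ with respect to $\theta$ satisfy
\begin{equation}\label{equ:modes}
    \big(e^{ij\Omega\tau}\chi_j^\pm\big)'=
    \begin{cases}
    -\dfrac{\Omega}{2g(0)}\,\dfrac{f\,e^{ij\Omega\tau}}U&\text{if }|j|=1,\\[2mm]
    0&\text{otherwise.}
    \end{cases}
\end{equation}
By Lemma~\ref{lem:Fatou}(3) and Cauchy's estimates, $\chi_j^+$ is holomorphic and $O(|x|^{-2})$ near $0$ in the sector $|\arg x|<\pi/4$. For $j\ge1$, the function $e^{ij\Omega\tau}\chi_j^+$ thus tends to $0$ along the ray $\arg x=-\pi/8$. Integrating \eqref{equ:modes}, we find that $\chi_j^+=0$ for $j\ge2$ and
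\begin{equation*}
    \chi_1^+(L/2)=\frac{\Omega}{2g(0)}\,\Lambda\Big(\log\Omega-\frac{i\pi}2\Big).
\end{equation*}
Under $x\mapsto L-x$ the functions $U$ and $f$ are even and $\tau$ is odd. So the same argument at the right end gives $\chi_j^-=0$ for $j\ge2$ and
\begin{equation*}
    \chi_1^-(L/2)=-\frac{\Omega}{2g(0)}\,\Lambda\Big(\log\Omega+\frac{i\pi}2\Big).
\end{equation*}
The coefficients with $j<0$ are the complex conjugates, and $e^{ij\Omega\tau}(\chi_j^+-\chi_j^-)$ is constant for every $j$. Hence
\begin{equation*}
    \Psi_+^1-\Psi_-^1=\text{const}+\frac{\Omega\,\MM(L)}{g(0)}\cos(\theta-\Omega\tau).
\end{equation*}
It remains to insert this in $F=\log(\partial_x\Psi_-/\partial_x\Psi_+)|_{x=L/2}$, which is analytic in $(\theta,\rho)$.
\end{proof}

We need $\MM(L)\ne0$ on short circles, whereas the integral is easy to estimate only on long ones. Analytic continuation connects the two cases.

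\begin{proposition}\label{prop:Melnikov}
We have $\MM(L)\ne0$ for all sufficiently small $L>0$.
\end{proposition}

\begin{proof}
The function $\Omega\tau$ and the form $f\,dx/U$ do not change if $(G,L)$ is replaced by $(\widetilde G_L,1)$, as in \eqref{equ:rescale}. For $L>0$ this only multiplies $\Omega$ by a positive number. After this replacement, for every $L\ge0$, the function $U$ is negative on $(0,1)$ and has a zero of order exactly two at $0$. By Lemma~\ref{lem:Green}, $\Omega^2$ and $\Lambda(\ell)$ are then holomorphic for $L$ in a neighbourhood of $[0,\infty)$ and $\ell\in\mathbb C$, and $\Omega^2>0$ at $L=0$. In particular $\MM$ is analytic at $L=0$. If the proposition is false, $\MM$ vanishes identically near $0$.

Continue this identity along the positive axis, avoiding the zeros of $\Omega^2$ by small detours. If there are such zeros, let $N$ be the order of the first one, and otherwise let $N=0$. A loop around the first zero changes $\log\Omega$ by $\pm i\pi N$, and we may insert any number of these loops. Consequently, for every $L>0$ with $\Omega^2\ne0$, the right-hand side of \eqref{equ:Melnikov} vanishes for some determination of $\log\Omega$ with $|\im\log\Omega|\le\pi N$. We return to the original variables and reach a contradiction by showing that, along some sequence $L\to\infty$,
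\begin{equation}\label{equ:limit}
    \Lambda(\ell)\to1\quad\text{if $\omega^2=-\Omega^2$ and $\im\ell$ stays bounded.}
\end{equation}

Let $\Gamma$ be the decaying fundamental solution of $A$ on the line, so that $G=\sum_j\Gamma(\cdot+2jL)$. Its Fourier transform $1/a$ is positive, whence $\Gamma(0)>0$, $\Gamma''(0)<0$ and $\Gamma(x)<\Gamma(0)$ for $x>0$. For $x\ge0$ it is a finite sum of nonzero polynomials times exponentials $e^{-zx}$ with $\re z>0$. If $\kappa$ is the least of these real parts, then $\limsup_{x\to\infty}e^{\kappa x}|\Gamma''(x)|>0$ and $G''(L)=2\Gamma''(L)+O(e^{-2\kappa L})$. Put $\iota=e^{-\kappa L/4}$. By \eqref{equ:Omega} there is a sequence $L\to\infty$ along which
\begin{equation}\label{equ:sequence}
    e^{-\kappa L}\le|\Omega|\le\iota .
\end{equation}

On $[0,L/2]$ and on any fixed disc about $0$ we have $g=\Gamma+O(\iota)$ and $b=O(\iota)$, together with derivatives, where $\Gamma$ is continued from $x>0$. Also $b$ is even, with $b(0)=0$ and $b''(0)=G''(L)$. We can therefore fix $r_0$ such that, uniformly for large $L$, the function $1/U$ is bounded on $[r_0,L/2]$, while for $|x|\le r_0$ and bounded $\arg x$
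\begin{gather*}
    \frac1U=-\frac\alpha{x^2}\,(1+O(x)),\qquad \tau=\frac\alpha x+O(L+|\log x|),\\
    2(gb'-g'b)=\Omega^2x+O(\iota x^3).
\end{gather*}
Here $\alpha\to-2/\Gamma''(0)$. The segment and the circular arc contribute $O(\iota L)$ to \eqref{equ:Lambda}. On the radial piece put $x=\alpha\omega/t$, so that $t$ runs from $t_0=\alpha|\omega|/r_0$ to $+\infty$. By \eqref{equ:sequence}, $t_0\to0$ and $|\log t_0|=O(L)$. Using $\omega^2=-\Omega^2$ we obtain
\begin{equation*}
    \Lambda(\ell)=\int_{t_0}^\infty\Big(t+O(\iota)+O\big(\iota/t\big)\Big)\,e^{-t+O(\iota(L+t))}\,dt+O(\iota L).
\end{equation*}
This tends to $\int_0^\infty te^{-t}dt=1$, which proves \eqref{equ:limit}.
\end{proof}

\begin{example}\label{exa:HH}
For the operator $A=(1-D^2)(4-D^2)$ of \cite{HH03} one finds
\begin{equation*}
    G''(L)=\frac1{6\sinh L}\Big(1-\frac1{\cosh L}\Big)>0
\end{equation*}
for all $L$, and \eqref{equ:sequence} holds for all large $L$. Thus $\MM$ is analytic on $[0,\infty)$ and tends to $2$ at infinity. It has at most finitely many zeros.
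\end{example}


\section{Symbolic dynamics for three pulsons}

From now on we fix $L$ with $G''(L)>0$ and $\MM(L)\ne0$, and then a small $\rho>0$. Let $E$ be the energy of the orbit $\gamma$. By Lemma~\ref{lem:expansion}, $F$ has a simple zero $\theta_0$. Since $Y_+/Y_-$ is constant along test particles, we have $\nu F'+V\partial_x\log(Y_+/Y_-)=0$ at $x=L/2$. As $Y_+=Y_-$ at $(\theta_0,L/2)$, it follows that
\begin{equation}\label{equ:d}
    d:=d_-(\theta_0)-d_+(\theta_0)\ne0 .
\end{equation}

A \emph{state} of three pulsons is a point $w=(x_1,x_2,x_3,p_1,p_2,p_3)$ with
\begin{equation*}
    x_1<x_2<x_3<x_1+2L,\qquad p_i>0,\qquad p_1+p_2+p_3=2 .
\end{equation*}
States which differ by a translation are identified. We write
\begin{equation*}
    u_w=\sum_ip_i\,G(\cdot-x_i),\qquad B_i(w)=\frac{u_w''(x_i)}{p_i},\qquad \Delta(w)=2x_2-x_1-x_3 .
\end{equation*}
The functions $B_i$ will govern the contraction of the smooth bumps in Section~\ref{sec:smooth}. Equations \eqref{equ:pulsons} are invariant under the relabelling
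\begin{equation*}
    Rw=(x_3-2L,x_1,x_2,p_3,p_1,p_2),
\end{equation*}
which has order three.

\begin{definition}
Let $w(t)$ be a continuous curve with $\Delta(w(0))=0$. Put $t_0=0$, and let $t_j$ be the first time after $t_{j-1}$ at which $\Delta(R^jw(t))=0$, if there is one. We call $R^jw(t_j)$ the $j$-th \emph{return} of the curve.
\end{definition}

The \emph{merged state} of $w$ consists of the two pulsons $(X,P)$ and $(x_3,p_3)$, where $P=p_1+p_2$ and $PX=p_1x_1+p_2x_2$. If it is close to $\gamma$, it lies on a closed orbit of \eqref{equ:two} and has a phase $\theta=\theta(w)$. On the part of the hypersurface $\Delta=0$ where $p_2$ is small and the merged state is close to $\gamma$, we use the coordinates $H$, $\theta$ and
\begin{equation*}
    J=p_2\,Y_+(\theta,L/2).
\end{equation*}

\begin{proposition}\label{prop:return}
For small $J$, the solution of \eqref{equ:pulsons} starting at the point $(E,\theta,J)$ has a first return $(E,\theta',J')$, at a time $T$. On $[0,T)$ we have $p_3>4/5$ and $\Delta(Rw)>0$, and the zero of $\Delta(Rw)$ at $T$ is simple. As $J\to0$, uniformly in $\theta$,
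\begin{gather}
    \log J'=\log J+F(\theta')+o(1),\label{equ:kick}\\
    T=\frac{\pi+o(1)}{2\bar\beta\sqrt J},\qquad \theta'=\theta+\pi+\nu T+o(1)\pmod{2\pi},\label{equ:twist}\\
    J\int_0^T(B_1,B_2,B_3)\,dt=\big(d_-(\theta'),\,-d_+(\theta),\,0\big)+o(1).\label{equ:drift}
\end{gather}
\end{proposition}

\begin{proof}
Let $S$ be a large number. In this proof $o(1)$ refers to the limit $J\to0$ followed by $S\to\infty$, and the constants in $O(\cdot)$ and $\asymp$ do not depend on $S$, once $J$ is small enough. This suffices, because the statement does not involve $S$. Put $u=u_w$ and
\begin{equation*}
    r=x_2-x_1,\qquad C=r\sqrt{p_1p_2},\qquad p_1=P\cos^2\zeta,\quad p_2=P\sin^2\zeta,
\end{equation*}
with $0<\zeta<\pi/2$, so that $2C=Pr\sin2\zeta$. The motion has three stages.

\emph{The approach.} In the variables $x_i$, $p_1$, $p_3$ and $q=p_2/J$, the equations are smooth up to $J=0$. There they describe the orbit $\gamma$ and a test particle which starts from $L/2$ with $qY_+=1$. By Lemma~\ref{lem:Fatou}, $\Psi_+$ grows at the rate $\nu$ along this particle, and $\Psi_+\asymp1/y$ near the left end. Continuous dependence on $[0,S]$, Lemma~\ref{lem:Fatou}(2) and \eqref{equ:invariants} give
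\begin{equation}\label{equ:approach}
\begin{gathered}
    r(S)\asymp1/S,\qquad C(S)^2=J(1+o(1)),\\
    J\int_0^S(B_1,B_2,B_3)\,dt=(0,-d_+(\theta),0)+o(1).
\end{gathered}
\end{equation}

\emph{The exchange.} Let $C_1=C(S)$ and $\zeta_1=\zeta(S)\asymp C_1S$. Consider the maximal time interval starting at $S$ on which
\begin{equation*}
    \zeta_1\le\zeta\le\pi/2-\zeta_1,\qquad C_1/2\le C\le2C_1,
\end{equation*}
and the merged state lies in a fixed small compact neighbourhood of $\gamma$. On this interval $C\le r=O(1/S)$.

We have $\sum_{i\le2}p_i(x_i-X)=0$ and $\sum_{i\le2}p_i(x_i-X)^2=C^2/P=O(J)$. Since $G''$ is Lipschitz, Taylor's formula shows that $u$ differs from the velocity field of the merged state by $O(J)$ in the $C^1$ norm, and that the merged state has energy $E+O(J)$. Hence that state is within $O(J)$ of $\gamma$. Moreover $\dot P=-\dot p_3$ and
\begin{equation*}
    P\dot X=\sum_{i\le2}p_i\big(u(x_i)-u_x(x_i)(x_i-X)\big)=Pu(X)+O(J).
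\end{equation*}
So the merged state solves \eqref{equ:two} up to $O(J)$, and $\dot\theta=\nu+O(J)$. Next, \eqref{equ:pulsons} yields
\begin{align}
    \dot\zeta&=C\,\frac{u_x(x_1)-u_x(x_2)}{2Pr}=C\big(\beta(\theta)+O(r)\big),\label{equ:zeta}\\
    \frac{\dot C}C&=\frac{u(x_2)-u(x_1)}r-\frac{u_x(x_1)+u_x(x_2)}2=O(r^2).\label{equ:C}
\end{align}
The last estimate is the error of the trapezoidal rule. Since $\beta>0$, the angle $\zeta$ increases at a rate comparable to $C_1$, and
\begin{equation}\label{equ:r2}
    \int r^2\,dt=O\Big(C_1\int_{\zeta_1}^{\pi/2-\zeta_1}\frac{d\zeta}{\sin^22\zeta}\Big)=O(C_1/\zeta_1)=O(1/S).
\end{equation}
Thus $C=C_1(1+O(1/S))$ by \eqref{equ:C}, and the interval ends at a time $S'$ at which $\zeta=\pi/2-\zeta_1$. Integrating \eqref{equ:zeta} and using $\dot\theta=\nu+O(J)$, we get
\begin{equation}\label{equ:duration}
    \bar\beta\sqrt J\,(S'-S)=\pi/2+o(1).
\end{equation}
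Finally $1/p_i=O(r^2/C^2)$ for $i=1,2,3$, so \eqref{equ:r2} gives $J\int_S^{S'}|B_i|\,dt=O(1/S)$.

\emph{The departure.} At the time $S'$ we have $r\asymp1/S$, $p_1\asymp JS^2$ and $p_1p_2r^2=J(1+o(1))$. The light pulson is now the middle one of $Rw$. As in the first stage, it is approximated for $J\to0$ by a test particle, with $q=p_1/J$. This particle starts at the distance $r$ from the right end of its gap, so that $qY_-=1+o(1)$. It reaches $L/2$ after a time $O(S)$, and crosses this point transversally because $V(\theta,L/2)<0$. Let $T$ be the corresponding zero of $\Delta(Rw)$. By \eqref{equ:invariants},
\begin{equation}\label{equ:departure}
\begin{gathered}
    p_1(T)\,Y_-(\theta',L/2)=J(1+o(1)),\\
    J\int_{S'}^T(B_1,B_2,B_3)\,dt=(d_-(\theta'),0,0)+o(1).
\end{gathered}
\end{equation}

During the first two stages $\Delta(Rw)=(x_1+2L-x_3)-r$ is at least $L/2-O(\rho)-o(1)>0$, so $T$ is the first return time. Throughout the motion $p_3=1+O(\rho)+o(1)$. Since $J'=p_1(T)Y_+(\theta',L/2)$, formula \eqref{equ:kick} follows from \eqref{equ:departure}. Adding the contributions of the three stages gives \eqref{equ:drift} and, by \eqref{equ:duration}, the estimate for $T$. The phase of $w$ advances by $\nu T+O(JT)+o(1)=\nu T+o(1)$. At the time $T$ the relabelling exchanges the two heavy pulsons, which adds $\pi+o(1)$ to the phase. This proves \eqref{equ:twist}.
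\end{proof}

We will apply the proposition to curves which are only approximate solutions.

\begin{definition}
An \emph{$\varepsilon$-solution} is a $C^1$ curve $w(t)=(x_i(t),p_i(t))$ with $\sum p_i=2$ and $|H(w)-E|\le\varepsilon$, which satisfies each of the equations \eqref{equ:pulsons}, for $u=u_w$, with an error at most $\varepsilon$.
\end{definition}

Choose a small $h_1>0$, so that $F(\theta_0-h_1)$ and $F(\theta_0+h_1)$ have opposite signs. Then choose $0<h_2\le h_1$ with
\begin{equation}\label{equ:h2}
    3h_2<|F(\theta_0\pm h_1)| ,
\end{equation}
then a small $\delta>0$, and finally a small $\varepsilon>0$. Consider the box
\begin{equation*}
    \QQ=\big\{\Delta=0,\ |H-E|\le\varepsilon,\ |\theta-\theta_0|\le h_1,\ |\log(J/\delta)|\le h_2\big\}.
\end{equation*}
A path in $\QQ$ \emph{crosses} $\QQ$ if it joins the two faces $\log(J/\delta)=\pm h_2$. Let $T_*$ exceed by $1$ the largest return time of the exact solutions starting in $\QQ\cap\{H=E\}$.

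By Gronwall's inequality, an $\varepsilon$-solution starting in $\QQ$ stays within $O(\varepsilon)$ of one of these exact solutions for $t\le T_*$, as long as it is defined. So it stays in a compact $R$-invariant set $\KK$ of states, and neither $\KK$ nor $T_*$ depends on $\varepsilon$. If it is defined on $[0,T_*]$, it has a transversal first return before $T_*$, and $p_3\ge3/4$ until then. Relations \eqref{equ:kick}--\eqref{equ:drift} hold for it, with errors as small as we wish by the choice of $\delta$ and $\varepsilon$.

In three consecutive passages each pulson carries each of the three labels once. If $h_1$ is small, \eqref{equ:d} and \eqref{equ:drift} therefore give
\begin{equation}\label{equ:threereturns}
    \frac\delta d\int_{t_j}^{t_{j+3}}B_i(w)\,dt\ge\frac12,\qquad i=1,2,3,
\end{equation}
for every $\varepsilon$-solution whose returns of order $j,\dots,j+3$ lie in $\QQ$.

The next lemma is a path-stretching argument of the kind used for topological horseshoes, cf.\ \cite{KY01}. Let $T_0=(2N+1)\pi/\nu$ be an odd multiple of $\pi/\nu$ nearest to $\pi/(2\bar\beta\sqrt\delta)$. We say that a curve starting in $\QQ$ has the \emph{itinerary} $\sigma\in\Seq$ if all its returns exist and lie in $\QQ$, and
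\begin{equation}\label{equ:itinerary}
    \big|\nu(t_j-t_{j-1}-T_0)-2\pi\sigma_j\big|\le1,\qquad j\ge1 .
\end{equation}

\begin{lemma}\label{lem:itineraries}
Let $w_s(t)$ be continuous in $(s,t)\in[0,1]\times[0,\infty)$, and let $s\mapsto w_s(0)$ cross $\QQ$. Assume that $w_s$ is an $\varepsilon$-solution on $[0,t_j+T_*]$ whenever its first $j\ge0$ returns exist and lie in $\QQ$. Then every $\sigma\in\Seq$ is the itinerary of some $w_s$.
\end{lemma}

\begin{proof}
We construct compact intervals $[0,1]=I_0\supset I_1\supset\cdots$ with the following property. For $s\in I_j$ the first $j$ returns lie in $\QQ$ and satisfy \eqref{equ:itinerary}, their times are continuous in $s$, and the $j$-th return crosses $\QQ$ as $s$ runs over $I_j$.

Suppose that $I_j$ is given. For $s\in I_j$ the next return exists, and $T=t_{j+1}-t_j$ is continuous in $s$ by transversality. Since $J$ takes both values $\delta e^{\pm h_2}$, formula \eqref{equ:twist} shows that $\nu(T-T_0)$ covers $[-10,10]$ if $\delta$ is small. By the same formula, $\theta'$ has a continuous lift $\theta+\nu(T-T_0)+o(1)$. On some subinterval of $I_j$ this lift stays in $[\theta_0-h_1,\theta_0+h_1]+2\pi\sigma_{j+1}$ and runs from one endpoint to the other. There \eqref{equ:itinerary} holds for the index $j+1$. By \eqref{equ:kick} and \eqref{equ:h2}, $\log(J'/\delta)$ is larger than $h_2$ at one end of the subinterval and smaller than $-h_2$ at the other. So the subinterval contains an interval $I_{j+1}$ on which the new return crosses $\QQ$. Any $s\in\bigcap_jI_j$ has the required itinerary.
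\end{proof}

Different itineraries can be told apart by looking at the velocity field alone.

\begin{lemma}\label{lem:separation}
There is $\varepsilon_1>0$ with the following property for all small $\varepsilon$. If two $\varepsilon$-solutions $w,w'$ have itineraries with $\sigma_j\ne\sigma'_j$, then
\begin{equation*}
    \max_{0\le t\le jT_*}\dist\big(u_{w(t)},u_{w'(t)}\big)\ge\varepsilon_1 .
\end{equation*}
\end{lemma}

\begin{proof}
Both curves stay in the compact set $\KK'=\KK\cap\{\max p_i\ge3/4\}$, on which $R$ has no fixed point. Since $Au_w$ is the sum of the point masses $p_i$ at the points $x_i$, two states have $\dist(u_w,u_{w'})=0$ only if they differ by a power of $R$. Suppose that the inequality fails. If $\varepsilon_1$ is small, compactness shows that for $t\le jT_*$ the state $w'(t)$ is as close as we wish to $R^lw(t)$, for some $l\in\{0,1,2\}$. By continuity $l$ does not depend on $t$. It is $0$, because the second pulson is the only light one in both initial states.

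By Proposition~\ref{prop:return} and compactness there is $c>0$, independent of $\varepsilon$, such that $\Delta(R^iw(t))\ge c$ for $t_{i-1}\le t\le t_i-1/\nu$, and likewise for $w'$. We claim that $|t_i-t_i'|\le1/\nu$ for $i\le j$. Assume this for $i-1$, and say $t_i\le t_i'$. Then $t_i\ge t'_{i-1}$ by \eqref{equ:itinerary}, as $T_0$ is large. Since $\Delta(R^iw(t_i))=0$, we have $\Delta(R^iw'(t_i))<c$, which forces $t_i\ge t_i'-1/\nu$. This proves the claim. Now \eqref{equ:itinerary} gives $2\pi|\sigma_j-\sigma_j'|\le4$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:pulsons}
If $G''(L)>0$ and $\MM(L)\ne0$, in particular for all small $L$, the system of three pulsons with positive momenta on the circle of length $2L$ has a chaotic family of solutions, all with the same energy and total momentum.
\end{theorem}

\begin{proof}
Apply Lemmas~\ref{lem:itineraries} and~\ref{lem:separation} to the exact solutions starting on the segment
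\begin{equation}\label{equ:segment}
    H=E,\qquad\theta=\theta_0,\qquad\log(J/\delta)=(2s-1)h_2,\qquad 0\le s\le1 .
\end{equation}
Those which have an itinerary stay in $\KK$, and $w\mapsto u_w$ is continuous with values in $H^k$. The hypotheses hold for small $L$ by Lemma~\ref{lem:Green} and Proposition~\ref{prop:Melnikov}.
\end{proof}

For the operator of Example~\ref{exa:HH} the theorem applies to all but finitely many lengths.


\section{Chaotic geodesics on \texorpdfstring{$\DiffS$}{Diff(S1)}}\label{sec:smooth}

Pulsons are not smooth, and continuity of the flow would let smooth solutions follow them only for a finite time. We now construct smooth solutions which define $\varepsilon$-solutions for all time.

Fix an even smooth function $\psi$ with support in $[-1,1]$ and integral $1$, and let $\psi_\lambda(x)=\lambda^{-1}\psi(x/\lambda)$. Let $(x_i^0,p_i^0)$ be the point of the segment \eqref{equ:segment} with parameter $s$, translated so that $x_1^0=0$. For $0<\lambda\le|\mu|$, consider the smooth $2L$-periodic solution of \eqref{equ:Euler} whose initial momentum is given, over one period, by
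\begin{equation}\label{equ:data}
    m(0)=\sum_{i=1}^3m_0^i,\qquad m_0^i(x)=p_i^0\,\psi_\lambda(x-x_i^0)-\mu\,\psi_\lambda'(x-x_i^0).
\end{equation}
Let $\varphi$ be the corresponding geodesic. By \eqref{equ:transport}, $m$ is the sum of three bumps $m^i$, defined by $m^i(t,\varphi)\varphi_x^2=m_0^i$. Each of them satisfies $m^i_t+um^i_x+2u_xm^i=0$. Set
\begin{gather*}
    x_i(t)=\varphi(t,x_i^0),\qquad \lambda_i(t)=\lambda\,\varphi_x(t,x_i^0),\\
    p_i(t)=\int m^i\,dx,\qquad \mu_i(t)=\int(x-x_i)\,m^i\,dx .
\end{gather*}
The curve $w_s(t)=(x_i(t),p_i(t))$ is continuous in $(s,t)$ and starts at $(x_i^0,p_i^0)$. We have $\sum p_i=2$ and $\mu_i(0)=\mu$. In what follows, the constants $c,K>0$ and those in $O(\cdot)$ may depend on the choices made up to and including $\delta$, but not on $\varepsilon,\mu,\lambda,s,t$ or the number of returns.

\begin{proposition}\label{prop:smooth}
Given a small $\varepsilon>0$, let $\mu$ be sufficiently small and of the same sign as $d$, and then let $\lambda$ be sufficiently small. If the first $j\ge0$ returns of $w_s$ exist and lie in $\QQ$, then $w_s$ is an $\varepsilon$-solution on $[0,t_j+T_*]$. On this interval
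\begin{equation}\label{equ:contraction}
    \lambda_i(t)\le K\lambda\,e^{-c|\mu|t},
\end{equation}
and for every Lipschitz function $v$
\begin{equation}\label{equ:weak}
    \Big|\int v\,m^i\,dx-p_i\,v(x_i)\Big|\le K|\mu|\,\|v'\|_\infty .
\end{equation}
\end{proposition}

\begin{proof}
Write $w=w_s$. Let $[0,t^*]$ be the largest initial subinterval of $[0,t_j+T_*]$ on which, for $i=1,2,3$ and $|x-x_i^0|\le\lambda$,
\begin{equation}\label{equ:bootstrap}
    |p_i|\le3,\qquad \frac12\le\frac{\varphi_x(t,x)}{\varphi_x(t,x_i^0)}\le2,\qquad
    \lambda_i(t)+\int_0^t\lambda_i\,dt'\le\sqrt\lambda .
\end{equation}
We prove the assertions on $[0,t^*]$ and show that the inequalities \eqref{equ:bootstrap} are strict there. It then follows that $t^*=t_j+T_*$.

Since $\|m_0^i\|_{L^1}\le K|\mu|/\lambda$, the second condition in \eqref{equ:bootstrap} gives
\begin{equation}\label{equ:support}
    \operatorname{supp}m^i\subset[x_i-2\lambda_i,x_i+2\lambda_i],\qquad \|m^i\|_{L^1}\le K|\mu|/\lambda_i .
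\end{equation}
This implies \eqref{equ:weak}. Taking for $v$ the translates of $G$, $G'$ and $G''$, we obtain
\begin{equation}\label{equ:C2}
    \|u-u_w\|_{C^2}=O(\mu),\qquad \|u\|_{C^2}=O(1).
\end{equation}
Now $\dot x_i=u(x_i)$ and $\dot p_i=-\int u_xm^i\,dx$. By \eqref{equ:weak} and \eqref{equ:C2}, the curve $w$ satisfies \eqref{equ:pulsons} up to $O(\mu)$, and the conserved energy $\frac12\sum_i\int um^i\,dx$ equals $H(w(t))+O(\mu)$. As $H(w(0))=E$, it is an $\varepsilon$-solution for small $\mu$. Applying to each passage the discussion which precedes \eqref{equ:threereturns}, we see that $w(t)\in\KK$. In particular $c\le p_i<2$, and the three bumps stay at distance at least $c$ from one another on the circle. Since each passage lasts at most $T_*$, inequality \eqref{equ:threereturns} gives
\begin{equation}\label{equ:average}
    \mu\int_0^tB_i(w)\,dt'\ge|\mu|\,(ct-K).
\end{equation}

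The dipole moments are almost constant. Indeed, by \eqref{equ:support} and \eqref{equ:C2},
\begin{equation*}
    \dot\mu_i=\int\big(u(x)-u(x_i)-(x-x_i)u_x(x)\big)\,m^i\,dx=O(\mu\lambda_i),
\end{equation*}
so that $\mu_i=\mu(1+O(\sqrt\lambda))$.

We turn to the widths. Write $u=G*m^i+v_i$, where $v_i$ is the field of the other two bumps. Since $G$ is smooth outside $2L\mathbb Z$, estimates \eqref{equ:weak} and \eqref{equ:support} show that $v_i'''=O(1)$ near $x_i$ and that
\begin{equation*}
    p_iG''(0)+v_i''(x_i)=u_w''(x_i)+O(\mu).
\end{equation*}
The function $G'$ is odd, so $\int(G'*m^i)\,m^i\,dx=0$. Taylor's formula and \eqref{equ:support} now yield
\begin{align*}
    \dot p_i&=-\int v_i'\,m^i\,dx=-p_iv_i'(x_i)-\mu_iv_i''(x_i)+O(\mu\lambda_i),\\
    \dot\lambda_i/\lambda_i&=u_x(x_i)=v_i'(x_i)-\mu_iG''(0)+O(\mu\lambda_i),
\end{align*}
where the second line uses $G'(x)=G''(0)x+O(x^2)$. The terms $v_i'(x_i)$ cancel in the combination
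\begin{equation*}
    \frac d{dt}\log(p_i\lambda_i)=-\mu\Big(B_i(w)+O\big(|\mu|+\sqrt\lambda\big)\Big).
\end{equation*}
Together with \eqref{equ:average} and $c\le p_i<2$, this proves \eqref{equ:contraction} for small $\mu$ and $\lambda$.

It follows that $\lambda_i+\int_0^t\lambda_i\,dt'\le K\lambda/|\mu|$. Moreover, for $|x-x_i^0|\le\lambda$,
\begin{equation*}
    \Big|\log\frac{\varphi_x(t,x)}{\varphi_x(t,x_i^0)}\Big|
    \le\int_0^t\big|u_x(\varphi(t',x))-u_x(x_i)\big|\,dt'\le\frac{K\lambda}{|\mu|} .
\end{equation*}
If $\lambda$ is small compared with $\mu^2$, all the inequalities \eqref{equ:bootstrap} are therefore strict.
\end{proof}

\begin{theorem}\label{thm:main}
Let $A$ be the inertia operator of the $H^k$ metric with $k\ge2$, or more generally let $A=a(-iD)$ with $a$ an even real polynomial of degree $2k\ge4$, positive on $\Real$. Then every $H^k$-neighbourhood of the rigid rotation $u\equiv1$ contains a smooth arc $[0,1]\to\CS$ which carries the initial values of a chaotic family of smooth solutions of \eqref{equ:Euler}. In particular, the closure in $H^k(\Circle)$ of their forward orbits is a compact set on which the flow has positive topological entropy.
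\end{theorem}

\begin{proof}
Take $L=\pi/n$ with $n$ large. By Lemma~\ref{lem:Green} and Proposition~\ref{prop:Melnikov} we have $G''(L)>0$ and $\MM(L)\ne0$, so the preceding constructions apply. As $s$ varies, the velocities defined by \eqref{equ:data} form a smooth arc in $\CS$. By Proposition~\ref{prop:smooth}, the curves $w_s$ satisfy the hypotheses of Lemma~\ref{lem:itineraries}. For each $\sigma\in\Seq$ choose $s$ such that $w_s$ has the itinerary $\sigma$, and let $u^\sigma$ be the corresponding smooth solution. Then $w_s$ is an $\varepsilon$-solution on $[0,\infty)$, and \eqref{equ:weak} holds for all $t\ge0$.

Apply \eqref{equ:weak} to exponentials. It shows that the $l$-th Fourier coefficient of $u^\sigma(t)$ is $O((1+|l|)^{1-2k})$, and that of $u^\sigma(t)-u_{w_s(t)}$ is $O(|\mu|(1+|l|)^{1-2k})$. Since $\sum_{l\ge1}l^{2-2k}<\infty$, the functions $u^\sigma(t)$ form a relatively compact subset of $H^k$, and
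\begin{equation}\label{equ:close}
    \|u^\sigma(t)-u_{w_s(t)}\|_{H^k}=O(\mu).
\end{equation}
For small $\mu$, Lemma~\ref{lem:separation} now gives the second condition of Definition~\ref{def:chaos}, with $\varepsilon_0=\varepsilon_1/2$. The assertion about the entropy follows from Remark~\ref{rem:entropy}.

It remains to locate the arc. At $t=0$ the estimate \eqref{equ:close} holds for every $s\in[0,1]$. If $\rho$, $\delta$ and $\mu$ are successively chosen small, the whole arc is therefore as close as we wish in $H^k$ to $G+G(\cdot-L)$. Now
\begin{equation*}
    La(0)\big(G(x)+G(x-L)\big)=1+\sum_{j\ne0}\frac{a(0)}{a(2nj)}\,e^{2injx}
\end{equation*}
tends to $1$ in $H^k(\Circle)$ as $n\to\infty$. The scaling $u\mapsto cu(ct,x)$ with $c=La(0)$ preserves chaotic families, and it brings the arc into the prescribed neighbourhood.
\end{proof}


\section{Conclusion}

The dividing line between $k\le1$ and $k\ge2$, found in \cite{CK06} for the existence of a second Poisson structure, also separates the two integrable equations from chaotic ones. For the $H^1$ metric, smooth solutions with positive momentum move linearly on tori \cite{CM99}, and the periodic peakons form an integrable system for any number of particles \cite{BSS05}. For every higher metric three particles on a short circle suffice for chaos, and the chaos is inherited by geodesics of $\DiffS$ itself. The difference comes from the Green function. For $k=1$ it has a corner at the origin. For $k\ge2$ it is twice differentiable there, so that the ends of a gap are parabolic fixed points, and a bump with a dipole moment can contract indefinitely at finite energy.

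The result carries over to higher dimensions. A field $(u(t,x_1),0,\dots,0)$ on a torus $\mathbb T^N$ solves the Euler equation on $\mathrm{Diff}(\mathbb T^N)$ for the operator $(1-\sum_j\partial_j^2)^k$ exactly when $u$ solves \eqref{equ:Euler} with $A=(1-D^2)^k$. These equations, which are used in shape analysis, therefore have chaotic families of smooth solutions for every $k\ge2$ and every $N$.

The solutions of Theorem~\ref{thm:main} are compact in the energy norm but not in $\CS$: by \eqref{equ:transport} and \eqref{equ:contraction}, the maximum of $|m|$ grows exponentially. Their momentum changes sign, unlike that of the pulsons in Theorem~\ref{thm:pulsons}. We do not know whether smooth solutions with positive momentum can behave chaotically for all time, and we have not treated metrics of fractional order.


\end{document}
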